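\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Bl}{\operatorname{Bl}}

\title{Retract Rational Quartic Double Covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A smooth complex quartic double solid is never rational, and a very general
one is not retract rational. We construct a smooth quartic double solid that
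is retract rational. More generally, we give smooth retract rational
hypersurfaces $X_4\subset\PP(1^{(n+1)},2)$ in every dimension $n\geq 3$,
with examples over $\Q$ when $n$ is even. Thus retract rationality is not
deformation invariant among quartic double solids or quartic double fourfolds.
\end{abstract}

\maketitle

\section{Introduction}

A variety $X$ over a field $k$ is \textit{retract rational} if the identity
map of some dense open subset of $X$ factors through an open subset of an
affine space over $k$. Rational and stably rational varieties have this
property, and it implies unirationality. A smooth projective retract rational
variety has a decomposition of the diagonal \cite{CTP}, so any obstruction to
such a decomposition also rules out retract rationality.

For very general complex hypersurfaces, these obstructions now apply to cubic
threefolds \cite{EGS} and in all degrees at least four \cite{Hot,BBPZ}. Much
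less is known about constructions. Esser \cite{Ess} found many rational
weighted hypersurfaces whose degree is large compared to the weights,
answering a question of Okada \cite{Oka} in dimensions at least six. His new
examples have quotient singularities. Among smooth hypersurfaces, quadrics and
certain cubics of even dimension are classically rational, and Tschinkel and
Zhang \cite{TZ} recently found stably rational cubics in every dimension at
least three. To our knowledge, no smooth weighted hypersurface of dimension at
least three has been shown to be retract rational, apart from projective
spaces, quadrics and cubics.

The next family to consider consists of the double covers of $\PP^n$ branched
along a smooth quartic. These are the smooth hypersurfaces
$X_4\subset\PP(1^{(n+1)},2)$, called \textit{quartic double solids} when
$n=3$. The Artin--Mumford threefold \cite{AM} is a nodal quartic double solid.
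Voisin proved that every smooth complex quartic double solid is irrational
\cite{V88}, and she introduced the specialization method to show that a very
general one has no decomposition of the diagonal \cite{V15}. The corresponding
results for $n=4$ are due to Cai, Harder and Lee \cite{CHL} and to Hassett,
Pirutka and Tschinkel \cite{HPT}. On the positive side, smooth quartic double
solids are unirational, and Dvorsky, Kaliman and Zaidenberg \cite{DKZ} showed
that they are algebraically elliptic. These results leave open the following
question.

\begin{question}\label{q:main}
Can a smooth quartic double cover of dimension $n\geq3$ be retract rational?
\end{question}

The answer is yes in every dimension. To describe the examples, let
\[
\Delta(x,y,z)=x^2y^2-4z(x^3+y^3)+18xyz^2-27z^4
\]
be the equation of the deltoid, the plane quartic with three cusps. Let
$\omega$ be a primitive cube root of unity. Fix real numbers $\theta\in(1,2)$
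and $a$ with
\begin{equation}\label{eq:theta}
(\theta^2+18\theta-27)^2=48(3-\sqrt3)\,\theta^3,
\qquad a=(3\sqrt3-5)\,\theta^3.
\end{equation}
Such a $\theta$ exists by the intermediate value theorem, and
$\sqrt3\in\Q(\theta)$.

\begin{theorem}\label{thm:main}
Let $n\geq3$, let $k$ be a field containing $\Q(\theta,\omega)$, and let
$g\in k[t_1,\ldots,t_{n-2}]$ be a nonzero quartic form. Then
\[
X=\{w^2=\Delta(x,y,z)+az^4+g(t_1,\ldots,t_{n-2})\}
\subset\PP_k(1^{(n+1)},2)
\]
is retract rational over $k$. It is smooth if the partial derivatives of $g$
vanish simultaneously only at the origin, for instance if
$g=t_1^4+\cdots+t_{n-2}^4$.
\end{theorem}

Combining this with \cite{V88,V15,CHL,HPT} gives the following.

\begin{corollary}
For $n=3$ and $n=4$, there are smooth complex quartic double covers of $\PP^n$
that are retract rational but not rational. Each of these two families also
has smooth members that are not retract rational.
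\end{corollary}

For even $n\geq4$ we also find examples that are retract rational over $\Q$
(Example~\ref{ex:Q}). We do not prove that any of these varieties is stably
rational.

The proof of Theorem~\ref{thm:main} uses an elliptic fibration on $X$ and the
rational self-map $\delta$ of $X$ given by multiplication by $2$ in its fibers.
We establish two criteria. The first, Theorem~\ref{thm:eight}, shows that
$\delta^3$ factors through an open subset of affine space. It comes from a
conic bundle on a double cover of $X$. The second, Theorem~\ref{thm:halve},
recovers a general point $\xi$ of $X$ rationally from $\delta(\xi)$ and
auxiliary affine parameters. It comes from a fibration of $X$ in cubic
surfaces that are $3$-isogenous to stably rational surfaces. The value of $a$
is chosen so that both criteria apply to the same elliptic fibration.

The stably rational surfaces are those of Beauville, Colliot-Th\'el\`ene,
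Sansuc and Swinnerton-Dyer \cite{BCSS}. We also use the composition law on a
cubic, as developed by Segre and Manin \cite{Man}. Applying it to a pair of
conjugate points is the standard device for proving unirationality of cubics
\cite{Kol}. As in \cite{TZ}, we reach higher dimensions by adding a form in
new variables.

Section~\ref{s:prelim} sets up the language of parametrized points.
Section~\ref{s:criteria} proves the two criteria, and Section~\ref{s:examples}
applies them.

\section{Preliminaries}\label{s:prelim}

All fields have characteristic zero. Let $V$ be a variety over $F$ and let $K$
be a field containing $F$. A point $p\in V(K)$ is \textit{generic} if it lies
over the generic point of $V$. We write $F(p)\subset K$ for the field of
definition of $p$. We say that $p$ is \textit{parametrized over} $F$ if
\[
p=\psi(u)
\]
for some open set $U\subset\A^N_F$, some $F$-morphism $\psi\colon U\to V$ and
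some $u\in U(K)$. Thus $V$ is retract rational if and only if its tautological
point in $V(F(V))$ is parametrized over $F$.

\begin{lemma}\label{lem:formal}
Let $V,W$ be varieties over $F$, and let $p\in V(K)$ and $q\in W(K)$.
\begin{enumerate}
\item If $p$ and $q$ are parametrized over $F$, then so is the image of $(p,q)$
under any $F$-rational map that is defined at $(p,q)$.
\item If $V$ is stably rational and $p$ is generic, then $p$ is parametrized
over $F$.
\item Suppose that $q$ is generic and parametrized over $F$. If $p$ is
parametrized over $F(q)$, then it is parametrized over $F$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), take the product of the two parametrizations and shrink it. For (2),
choose a dense open subset of some $V\times\A^M$ that is isomorphic to an open
subset of affine space. It contains $(p,c)$ for general $c\in F^M$. For (3), a
parametrization of $p$ over $F(q)\cong F(W)$ spreads out to a rational map
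$W\times\A^N\dashrightarrow V$. This map is defined at a point $(q,u)$ and has
value $p$ there, so (1) applies.
\end{proof}

In particular, a point parametrized over a finitely generated purely
transcendental extension of $F$ inside $K$ is parametrized over $F$.

The next lemma follows from a general theorem of Banecki \cite{Ban}. We give a
direct proof by Gromov's projection argument \cite{Gro}; see also \cite{BB}.

\begin{lemma}\label{lem:blowup}
Let $U\subset\A^N_F$ be open and let $Z\subset U$ be a smooth closed subscheme
of pure codimension $e\geq2$. Every $K$-point of $\Bl_ZU$ is parametrized
over $F$.
\end{lemma}

\begin{proof}
It suffices to treat a point of the exceptional divisor. It is represented by
$u\in Z(K)$ and a vector $\nu\in K^N\setminus T_uZ$. Let $\overline Z$ be the
closure of $Z$ in $\A^N$. Choose a general $F$-linear projection
$\pi\colon\A^N\to\A^{N-e+1}$, with kernel $\Lambda$. Since $F$ is infinite, a
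dimension count lets us assume that $\pi|_{\overline Z}$ is finite, that $u$ is
the only geometric point of $(u+\Lambda)\cap\overline Z$, and that
$\Lambda_K\cap(T_uZ+K\nu)=0$.

The fiber of $\pi|_{\overline Z}$ over $\pi(u)$ then has length one. By
Nakayama's lemma, $\pi|_{\overline Z}$ is a closed embedding over a
neighborhood of $\pi(u)$. Its image there is a hypersurface $\{h=0\}$. In
coordinates $(a,b)\in\A^{N-e+1}\times\A^{e-1}$, the ideal of $Z$ near $u$ is
therefore $(h(a),\,b-\chi(a))$, with $\chi$ regular at $\pi(u)$. The chart of
the blowup on which $h$ generates this ideal is an open subset of $\A^N$,
mapping to $U$ by
\[
(a,\lambda)\longmapsto(a,\ \chi(a)+h(a)\lambda).
\]
It contains our point because $dh(\pi(\nu))\neq0$.
\end{proof}

Let $Y$ be a cubic hypersurface. If $p,q\in Y$ are distinct and the line
joining them is not contained in $Y$, we write $p*q$ for its third point of
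intersection with $Y$. This is a morphism on the indicated open subset of
$Y\times Y$.

For a quadratic extension $F'/F$ with conjugation $\sigma$, we write $\Res$
for Weil restriction. If $U\subset\A^N_{F'}$ is open, then $\Res U$ is open in
$\A^{2N}_F$, and it becomes $U\times U^\sigma$ over $F'$.

Finally, we need the following theorem.

\begin{theorem}[{\cite[Th\'eor\`eme 1]{BCSS}}]\label{thm:BCSS}
Let $R\in F[\eta]$ be an irreducible monic cubic polynomial with discriminant
$D$. The surface $y_1^2-Dy_2^2=R(\eta)$ is stably rational over $F$.
\end{theorem}

\section{Retract rationality criteria for quartic double covers}
\label{s:criteria}

We begin with two ways of descending a parametrization along a quadratic
extension $F'/F$. In the first, $F'$ does not embed in $K$ over $F$, and the
point is replaced by the residual point of a tangent line. In the second, $F'$
is a subfield of $K$, and the point itself descends.

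\begin{lemma}\label{lem:tangent}
Let $Y$ be a geometrically integral cubic hypersurface of dimension $e\geq2$
over $F$, and let $p\in Y(K)$ be a smooth point. Let $F'/F$ be a quadratic
extension such that $K'=K\otimes_FF'$ is a field. Suppose that $p=\psi(u)$,
where $U\subset\A^N_{F'}$ is open, $\psi\colon U\to Y_{F'}$ is smooth, and
$u\in U(K')$. If $\ell\not\subset Y$ is a line over $K$ with
$\ell\cdot Y=2p+p'$, then $p'\in Y(K)$ is parametrized over $F$.
\end{lemma}

\begin{proof}
The image of $\psi$ lies in the smooth locus $Y^\circ$. Put
$W=\Res Y^\circ_{F'}$, and let $\widetilde W$ be its blowup along the natural
copy of $Y^\circ$. Over $F'$ this is the blowup of $Y^\circ\times Y^\circ$
along the diagonal. Each of its points determines a secant or tangent line,
and taking the residual point is a morphism to $Y$ wherever that line is not
contained in $Y$. This morphism is symmetric in the two factors, so it is
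defined over $F$. The pair $(p,\ell)$ is a $K$-point of $\widetilde W$ with
image $p'$.

The morphism $\Res\psi\colon\Res U\to W$ is smooth. Hence the preimage $Z$ of
$Y^\circ$ is smooth of codimension $e$, and
\[
\Bl_Z\Res U=\Res U\times_W\widetilde W.
\]
Regarding $u$ as a $K$-point of $\Res U$, we obtain a $K$-point of this blowup
over $(p,\ell)$. Now apply Lemma~\ref{lem:blowup}.
\end{proof}

\begin{lemma}\label{lem:split}
Let $Y$ be a smooth cubic surface over $F$, and let $F\subset F'\subset K$ with
$[F':F]=2$. Let $U\subset\A^N_{F'}$ be open, and let $\psi\colon U\to Y_{F'}$
be a morphism such that $\psi(U(F'))\cap Y(F)$ is Zariski dense in $Y$. Then
every point of $\psi(U(K))$ is parametrized over $F$.
\end{lemma}

\begin{proof}
Let $p=\psi(u)$. Since $Y$ is not a cone, we can choose $u_0\in U(F')$ such
that $q=\psi(u_0)$ lies in $Y(F)$ and the tangent plane at $q$ does not contain
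$p$. Then $p*q$ is defined and different from $q$, and $(p*q)*q=p$.

The rational map $(u_1,u_2)\mapsto\psi(u_1)*\psi^\sigma(u_2)$ on
$U\times U^\sigma$ descends to $\Res U$. Since $F'\subset K$, the pair
$(u,u_0^\sigma)$ is a $K$-point of $\Res U$, and its image is $p*q$. Thus $p*q$
is parametrized over $F$. So is $p=(p*q)*q$, because $q$ is an $F$-point.
\end{proof}

For the rest of this section, $X\subset\PP_k(1^{(n+1)},2)$ has an equation
\begin{equation}\label{eq:X}
w^2=(\tau^2-Q)^2-G.
\end{equation}
Here $n\geq3$, $\tau$ is one of the variables of weight one, and $Q$ and $G$
are forms of degrees $2$ and $4$ in the other $n$. We assume that $G\neq0$ and
$G\neq Q^2$. Let $K=k(X)$, and let $\xi\in X(K)$ be the tautological point.

Forgetting $\tau$ and $w$ gives an elliptic fibration
$X\dashrightarrow\PP^{n-1}$. After dehomogenizing, set $\alpha=(\tau^2-Q+w)/2$
and $\beta=\alpha\tau$. The generic fiber becomes
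\[
E:\quad \beta^2=\alpha(\alpha^2+Q\alpha+G/4).
\]
Translation by the $2$-torsion point $T=(0,0)$ is
$(\tau,w)\mapsto(-\tau,-w)$. The quotient by $T$ is the standard $2$-isogeny
\cite[III.4.5]{Sil}
\[
\varphi\colon E\to E',\qquad
E':\quad \beta'^2=\alpha'(\alpha'^2-2Q\alpha'+Q^2-G).
\]
The dual isogeny $\widehat\varphi$ has kernel generated by $T'=(0,0)$. We let
$\delta\colon X\dashrightarrow X$ be multiplication by $2$ on $E$. It is
dominant of degree $4$.

\subsection{Parametrizing a multiple of the generic point}

Under the hypothesis below, a double cover of $X$ is a conic bundle, while the
total space of $E'$ is fibered in cubic surfaces. The conic bundle gives a
parametrization after two quadratic extensions. The cubic surfaces let us
remove each extension, at the cost of doubling the point.

\begin{theorem}\label{thm:eight}
Let $m\neq\tau$ be a variable of weight one. Suppose that $G=A^2-C$, where
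\begin{enumerate}
\item $C$ is a nonzero quartic form that involves neither $m$ nor $\tau$;
\item $A$ is a quadratic form, and $m^2$ has the same nonzero coefficient $q$
in $A$ as in $Q$.
\end{enumerate}
Then $\delta^3(\xi)\in X(K)$ is parametrized over $k$.
\end{theorem}

\begin{proof}
Let $F=k(\PP^{n-2})\subset K$ be generated by the ratios of the weight one
variables other than $\tau$ and $m$, and set one of those variables equal to
$1$. Then $C\in F^*$, and $A$ and $Q$ are quadratic polynomials in $m$ over $F$.

With $\tau'=\beta'/\alpha'$, the equation of $E'$ reads
\begin{equation}\label{eq:S}
\alpha'\tau'^2=\alpha'^2-2Q\alpha'+Q^2-A^2+C.
\end{equation}
By (2), $Q^2-A^2$ has degree at most three in $m$. Hence \eqref{eq:S} defines
a geometrically integral cubic surface $S$ over $F$, with affine coordinates
$\alpha',\tau',m$. The generic plane section $\{m=\text{constant}\}$ is a smooth
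plane cubic isomorphic to $E'$. The line at infinity meets it twice at the
origin and once at $T'$, so three collinear points have sum $T'$. Put
\[
p_0=\varphi(\xi),\qquad p_1=T'-2p_0,\qquad p_2=T'-2p_1=T'+4p_0.
\]
These are generic points of $S$, and $p_{i+1}$ is the residual point of the
tangent line to $E'$ at $p_i$. That line is not contained in $S$.

Let $F_1=F(\sqrt C)$ and $K_1=K\otimes_FF_1$, which is a field. Equation
\eqref{eq:X} says that
\[
(w-\sqrt C)(w+\sqrt C)=(\tau^2-Q-A)(\tau^2-Q+A).
\]
Setting $\lambda=(w-\sqrt C)/(\tau^2-Q+A)$ exhibits $K_1$ as the function field
of the conic
\begin{equation}\label{eq:conic}
(\lambda^2-1)\tau^2+B(m)=0,\qquad B=Q+A+\lambda^2(A-Q)+2\sqrt C\,\lambda,
\end{equation}
over $F_1(\lambda)$. The leading term of $B$ is $2qm^2$. The discriminant of
$B$ is a polynomial in $\lambda$ with linear term $-16q\sqrt C\,\lambda\neq0$,
so the conic is smooth. Its points at infinity are defined over
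\[
F_2=F_1(\lambda)\Bigl(\sqrt{2q(1-\lambda^2)}\Bigr).
\]
The field $F_2$ is purely transcendental over $F_1$, being the function field
of a conic with an $F_1$-point at $\lambda=1$. It follows that the field
$K_2=K_1\otimes_{F_1(\lambda)}F_2$ is purely transcendental over $F_1$.

Thus $p_0\in S(K_2)$ is given by a dominant rational map
$\A^2_{F_1}\dashrightarrow S_{F_1}$. Restrict this map to an open set where it
is smooth, extend scalars to $F_2$, and apply Lemma~\ref{lem:tangent} to
$F_2/F_1(\lambda)$. We find that $p_1\in S(K_1)$ is parametrized over
$F_1(\lambda)$, and hence over $F_1$.

Since $p_1$ is generic, generic smoothness lets us take its parametrization to
be smooth. Lemma~\ref{lem:tangent}, applied to $F_1/F$, now shows that
$p_2\in S(K)$ is parametrized over $F$. (If $F_1=F$, use
Lemma~\ref{lem:formal}(1) instead.) Therefore
$\widehat\varphi(p_2)=8\xi=\delta^3(\xi)$ is parametrized over $F$, and hence
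over $k$.
\end{proof}

\subsection{Recovering a point from its double}\label{ss:deltoid}

We now suppose that $X$ is given by
\begin{equation}\label{eq:deltoid}
w^2=\Delta(x,y,z)+h(z,t_1,\ldots,t_{n-2}),
\end{equation}
where the quartic form $h$ is not a scalar multiple of $z^4$. The identity
\[
\Delta=\bigl(xy+6(x+y)z+9z^2\bigr)^2-4z(x+y+3z)^3
\]
puts \eqref{eq:deltoid} in the form \eqref{eq:X}, with
\begin{equation}\label{eq:QG}
\tau=\frac{x-y}{2},\quad s=x+y+3z,\quad
Q=\frac{s^2+18sz-27z^2}{4},\quad G=4s^3z-h.
\end{equation}

Set $z=1$ and $F_0=k(t_1,\ldots,t_{n-2})$. The element $b=h/4$ of $F_0$ is
transcendental over $\Q$. The substitution $w=xy+2v+9$ identifies $K$ with the
function field of the projective cubic surface $Y$ over $F_0$ with affine
equation
\begin{equation}\label{eq:Y}
x^3+y^3+vxy+v^2+9v+27-b=0.
\end{equation}
The affine part of $Y$ is smooth because $b$ is transcendental. The section at
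infinity is the curve $x^3+y^3+vxy=0$. Its only singular point is
$P=(0:0:1)$, in the coordinates $(x:y:v)$, and the term $v^2$ makes $Y$ smooth
there. So $Y$ is smooth. We regard $\xi$ as a generic point of $Y$.

Two pencils of plane sections of $Y$ will be used. The pencil
$\{x+y=\text{constant}\}$ has generic member $E$. The pencil
$\{v=\text{constant}\}$ has generic member
\[
\Gamma:\quad x^3+y^3+vxy+c=0,\qquad c=v^2+9v+27-b,
\]
which is smooth since $c\neq0$ and $v^3+27c\neq0$. Both curves pass through
$O=(-1:1:0)$ at infinity, and $O$ is a flex of $\Gamma$. We write $\oplus$,
$\ominus$ and $[j]$ for the group operations on $\Gamma$ with origin $O$, and
we keep $+$ for the group law of $E$.

\begin{proposition}\label{prop:three}
The point $[3]\xi\in Y(K)$ is parametrized over $F_0$.
\end{proposition}

\begin{proof}
Put $l_1=x^2/y$, $l_2=y^2/x$ and $L=F_0(l_1,l_2,v)$. Then $K=L(x)$ with
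$x^3=l_1^2l_2$. After adjoining $\omega$, this extension is Galois of degree
three, generated by $(x,y)\mapsto(\omega x,\omega^2y)$. This automorphism has no
fixed point on $\Gamma$, so it is translation by a point of order three, and it
leaves $[3]\xi$ unchanged. Hence $[3]\xi$ is defined over $K\cap L(\omega)=L$.
By Lemma~\ref{lem:formal}, it is enough to show that $L$ is stably rational
over $F_0$.

Equation \eqref{eq:Y} becomes $l_1l_2(l_1+l_2+v)+c=0$. In the coordinates
$e=-l_1-l_2-v$, $r=l_1+l_2$ and $d=l_1-l_2$, this is
\[
(e-4)r^2-4(2e-9)r-ed^2=4(e^2-9e+27-b).
\]
Multiplying by $e-4$ and completing the square gives
\[
\bigl((e-4)r-2(2e-9)\bigr)^2-e(e-4)d^2=4\Pi,
\qquad \Pi=(e-3)^3-b(e-4).
\]
So $L$ is the function field of the conic over $F_0(e)$ with quaternion symbol
$(e(e-4),\Pi)$. Let $D=4b-27$. We have
\[
4e\Pi=\bigl(e(2e-9)\bigr)^2-De(e-4),
\]
so $(De(e-4),e\Pi)=0$ in the Brauer group. Also
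$(e(e-4),e)=(-e,e)+(4-e,e)=0$. Therefore
\[
(e(e-4),\Pi)=(e(e-4),e\Pi)=(D,e\Pi).
\]
Substituting $e=D/\eta$, we get $\eta^4e\Pi=D^2R(\eta)$, where
\[
R(\eta)=\eta^3+(27-b)\eta^2-9D\eta+D^2.
\]
Thus $L$ is the function field over $F_0$ of the surface
$y_1^2-Dy_2^2=R(\eta)$.

The polynomial $\Pi$ is irreducible over $\Q(b)$, since it is linear in $b$ with
coprime coefficients. Its discriminant is $b^2D$. The cubic $R$ defines the same
field extension, so it is irreducible with discriminant $D$ up to a square. By
Theorem~\ref{thm:BCSS}, the surface is stably rational over $\Q(b)$, and hence
over $F_0$.
\end{proof}

Since $\xi=[2]\xi*[-3]\xi$, the proposition lets us recover $\xi$ from its
double on $\Gamma$. To combine it with Theorem~\ref{thm:eight}, we need the
corresponding statement for the double on $E$.

\begin{theorem}\label{thm:halve}
Let $X$ be given by \eqref{eq:deltoid}, and suppose that $\omega\in k$. Then
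$\xi\in X(K)$ is parametrized over $k(\delta(\xi))$.
\end{theorem}

\begin{proof}
Let $F=k(\delta(\xi))$. It contains the field $F_0(s)$ over which $E$ is
defined. Let $\sigma$ be the involution of $K$ with $\sigma\xi=\xi+T$, and let
$F'$ be its fixed field. Then $F\subset F'\subset K$, and both extensions are
quadratic. We will construct a map to which Lemma~\ref{lem:split} applies.

The section of $Y$ at infinity is parametrized by
\[
\gamma(\mu)=(\mu:\mu^2:-1-\mu^3).
\]
We have $\gamma(0)=P$ and $\gamma(-1)=O$, while $O_1=\gamma(-\omega)$ is a point
of $\Gamma$ different from $O$. Consider the rational map
$\A^2_K\dashrightarrow Y_K$ given by
\[
\psi_1(\mu_1,\mu_2)=\bigl(\xi*\gamma(\mu_1)\bigr)*
\bigl(\sigma\xi*\gamma(\mu_2)\bigr).
\]
It is unchanged when we apply $\sigma$ and interchange $\mu_1$ and $\mu_2$. It
therefore descends to an $F'$-rational map on
$\Res_{K/F'}\A^1\cong\A^2_{F'}$. We evaluate it at two points. In both cases
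each composition involves two distinct points, at least one of which is generic
over $F_0$ and so lies on no line of $Y$. Hence all the compositions are
defined.

The first point is $(-1,-1)$, which is an $F'$-point of the Weil restriction.
Here all three compositions take place on the plane cubic $E$. If
$\kappa\in E(F_0(s))$ is the sum of any three collinear points of $E$, the
value is
\[
q_0=\kappa-(\kappa-\xi-O)-(\kappa-\xi-T-O)=2\xi+T+2O-\kappa.
\]
This lies in $Y(F)$, because $2\xi=\delta(\xi)$.

The second is the $K$-point $(-\omega,0)$. Composition with $O$ interchanges $x$
and $y$, so it sends $\tau$ to $-\tau$. Composition with $P$ interchanges the two
roots $v$ of \eqref{eq:Y}, so it sends $w$ to $-w$. Thus $\sigma\xi*P=\xi*O$,
and the value of $\psi_1$ can be computed on $\Gamma$:
\[
\psi_1(-\omega,0)=(\xi*O_1)*(\xi*O)=[2]\xi\oplus O_1.
\]

By Proposition~\ref{prop:three} and Lemma~\ref{lem:formal}(1), the point
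$\zeta=[-3]\xi\ominus O_1$ has a parametrization $\psi_2\colon U_2\to Y$ over
$F_0$. It is dominant, because $\zeta$ is generic. Let $U$ be the domain of the
$F'$-rational map
\[
\psi=\psi_1*\psi_2\colon\ \A^2_{F'}\times U_2\dashrightarrow Y_{F'}.
\]
The points $[2]\xi\oplus O_1$ and $\zeta$ of $\Gamma$ are distinct, and their
composition is $\xi$. Hence $\xi\in\psi(U(K))$. On the other hand,
$\psi(U(F'))$ contains the $F$-point $q_0*\psi_2(u)$ for general
$u\in U_2(F_0)$. These points are Zariski dense, since $\psi_2$ is dominant and
composition with $q_0$ is birational. Lemma~\ref{lem:split} shows that $\xi$ is
parametrized over $F$ as a point of $Y$, and hence as a point of $X$.
\end{proof}

\section{Smooth examples}\label{s:examples}

It remains to find a smooth variety satisfying both criteria.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first check smoothness. The plane quartic $\Delta+az^4=0$ meets the line
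$z=0$ at $(1:0:0)$ and $(0:1:0)$, and its $z$-derivative is nonzero at both. On
the chart $z=1$, the critical points of $\Delta$ satisfy
\[
xy^2-6x^2+9y=x^2y-6y^2+9x=0.
\]
These equations imply $x^3=y^3$. Using the symmetry
$(x,y)\mapsto(\omega x,\omega^2y)$ we may assume that $x=y$, and then
$x(x-3)^2=0$. The critical values of $\Delta$ are therefore $-27$ and $0$, and
\begin{equation}\label{eq:smooth}
\{\Delta+az^4=0\}\text{ is smooth whenever }a\neq0,27.
\end{equation}
The number $a$ in \eqref{eq:theta} satisfies $0<a<2$. Since $g$ involves
separate variables, the branch quartic is smooth under the stated condition on
$g$, and so is $X$.

Now let $g$ be any nonzero quartic form. Then $X$ has the form
\eqref{eq:deltoid} with $h=az^4+g$, so Theorem~\ref{thm:halve} applies. We
verify the hypothesis of Theorem~\ref{thm:eight} for the forms $Q$ and $G$ in
\eqref{eq:QG}. Put $\rho=\theta/(1+\sqrt3)$. Since $(1+\sqrt3)^3=10+6\sqrt3$,
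we have $a=4\rho^3$. Replace $s$ and $z$ by the coordinates
\[
m=s-(1-\sqrt3)\rho z,\qquad l=s-(1+\sqrt3)\rho z=s-\theta z.
\]
Then $G=G_0-g$, where
\[
G_0=4z(s-\rho z)(s^2+\rho sz+\rho^2z^2)
=\frac{(m^2-l^2)\bigl((2+\sqrt3)m^2+(2-\sqrt3)l^2\bigr)}{4\sqrt3\,\rho}.
\]
In particular, $G_0$ is a quadratic form in $m^2$ and $l^2$. At the point
$(s,z)=(\theta,1)$ we have $l=0$, and \eqref{eq:theta} gives
\[
G_0=4\theta^3-a=(9-3\sqrt3)\theta^3
=\frac{(\theta^2+18\theta-27)^2}{16}=Q^2\neq0.
\]
So the coefficient $q$ of $m^2$ in $Q$ is nonzero, and the coefficient of $m^4$
in $G_0$ is $q^2$. Completing the square, we find $c_1,c_2\in k$ with
\[
G=(qm^2+c_1l^2)^2-(c_2l^4+g).
\]
The form $c_2l^4+g$ is nonzero and involves neither $m$ nor $\tau$. By
Theorem~\ref{thm:eight}, $\delta^3(\xi)$ is parametrized over $k$.

Each $\delta^i(\xi)$ is a generic point of $X$. Applying the field embedding
$(\delta^i)^*\colon K\to K$ to Theorem~\ref{thm:halve} shows that
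$\delta^i(\xi)$ is parametrized over $k(\delta^{i+1}(\xi))$. By
Lemma~\ref{lem:formal}(3), the points $\delta^2(\xi)$, $\delta(\xi)$ and $\xi$
are in turn parametrized over $k$. Hence $X$ is retract rational.
\end{proof}

In even dimensions, a line on a cubic hypersurface can take the place of
Theorem~\ref{thm:eight}. This removes the need for $\theta$ and $\omega$.

\begin{example}\label{ex:Q}
Let $j\geq1$ and $n=2j+2$. We claim that
\[
X=\Bigl\{w^2=\Delta(x,y,z)+4z^4+\sum_{i=1}^{j}r_it_i(r_i^2+t_i^2)\Bigr\}
\subset\PP_{\Q}(1^{(n+1)},2),
\]
which is smooth by \eqref{eq:smooth}, is retract rational over $\Q$.

Set $z=1$ and $w=xy+2v+9$. Then $K=\Q(X)$ is the function field of the cubic
hypersurface
\[
V:\quad x^3+y^3+vxy+v^2+9v+26=\frac14\sum_{i=1}^j(t_ir_i^3+t_i^3r_i)
\]
over $M=\Q(t_1,\ldots,t_j)$, in the variables $x,y,v,r_1,\ldots,r_j$. Its affine
part is smooth because $X$ is. Its section at infinity is singular only at the
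coordinate point of $v$, where $V$ is smooth. So $V$ is smooth. It contains the
line $\{r_1=\cdots=r_j=0,\ v=-6,\ x+y=-2\}$, because $x+y+2$ divides
$x^3+y^3+8-6xy$.

Blowing up this line gives a conic bundle over $\PP^{j+1}_M$. The exceptional
divisor is rational over $M$ and has degree two over the base. Let $F\subset K$
be the function field of the base and $F'$ that of the exceptional divisor. The
generic conic is smooth and has an $F'$-point, so $K\otimes_FF'$ is a purely
transcendental extension of $M$. As in the proof of Theorem~\ref{thm:eight}, we
may apply Lemma~\ref{lem:tangent} to $\xi$. We take for $\ell$ the tangent line
at $\xi$ to the plane cubic $\Gamma\subset V$ of Section~\ref{ss:deltoid}. It
follows that $[-2]\xi$ is parametrized over $F$, and hence over $\Q$. The same
is then true of the generic point $[2]\xi$.

By Proposition~\ref{prop:three}, $[-3]\xi$ is parametrized over
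$M(r_1,\ldots,r_j)$, which is a subfield of $\Q([2]\xi)$. Hence
$\xi=[2]\xi*[-3]\xi$ is parametrized over $\Q([2]\xi)$, and
Lemma~\ref{lem:formal}(3) proves the claim.
\end{example}

Both constructions use the variable of weight two to produce a rational curve
at infinity on the cubic surface $Y$. We have not found an analogue for smooth
quartic hypersurfaces in ordinary projective space.

\end{document}
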